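\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sym}{Sym}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

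\begin{document}

\title{Non-planar curves and the HOMFLY skein}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a planar curve singularity, the Euler characteristics of the punctual Hilbert schemes are determined by the HOMFLY polynomial of the link. We extend the relation with knot theory to every reduced curve on a rational surface singularity: the generating series is a Hecke algebra trace of the braids that make up the link of the curve. On a non-rational normal surface, the series is never an invariant of the link. For curves on singularities of type $A$, we give a closed formula for the stable pairs version of the series.
\end{abstract}

\tableofcontents

\section{Introduction}

Oblomkov and Shende \cite{OS} conjectured, and Maulik \cite{Ma} proved, that the Hilbert schemes of a planar curve singularity compute a knot invariant. Bejleri, Ranganathan, and Vakil \cite{BRV} showed that the generating series of these Hilbert schemes is rational for every reduced curve, and raised the question of whether it is still related to knot invariants when the curve is not planar. In this paper, we answer this question for curves on normal surface singularities. Such a curve defines a link in the three-manifold that bounds the surface germ.

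\subsection{Hilbert schemes and braids}

All germs in the introduction are complex algebraic, up to passing to an \'etale neighborhood. Let $C$ be a reduced curve germ with complete local ring $\cO_C$. Letting $I$ range over fractional ideals, we set
\begin{align*}
Z_C(t)&=\sum_{m\ge0}t^m\,\chi_{\tp}\{I\subset \cO_C:\ \dim \cO_C/I=m\},\\
P_C(t)&=\sum_{m\ge0}t^m\,\chi_{\tp}\{I\supset \cO_C:\ \dim I/\cO_C=m\}.
\end{align*}
These are the series of punctual Hilbert schemes and of stable pairs \cite{PT}. They agree when $C$ is Gorenstein.

Let $\mathcal H_n$ be the Hecke algebra over $\QQ(t)$, that is, the group algebra of the braid group modulo the relations $(T_i-1)(T_i+t)=0$. A trace on $\mathcal H_n$ is the same as an invariant of closed $n$-braids in the solid torus that satisfies the HOMFLY skein relation. The irreducible characters $\chi^\lambda$, $\lambda\vdash n$, form a basis of traces; we index them so that $\chi^{(n)}(T_i)=1$. For a braid $\beta$, put
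$$\ch\beta=\sum_{\lambda\vdash n}\chi^\lambda(\beta)\,s_\lambda\in\Sym_n,$$
where $\Sym_n$ is the space of symmetric functions of degree $n$ over $\QQ(t)$. We write $\langle g\rangle=g(1,t,t^2,\dots)$.

Let $\cF_n$ be the set of reduced germs $f(u,y)$ such that $f(0,y)$ has order $n$. The small roots of $f$ over a small circle $|u|=\epsilon$ trace out an $n$-braid $\beta_f$. The lowest order part of \cite[Theorem 1.1]{Ma}, expanded in Hecke characters as in \cite{Jo}, states that
\begin{equation}\label{maulik}
Z_C(t)=P_C(t)=\langle\ch\beta_f\rangle\qquad\text{for }C=\{f=0\}\subset\CC^2 .
\end{equation}

\subsection{Curves on rational surfaces}

Let $X$ be a rational surface singularity, possibly smooth. Let $\pi:Y\to X$ be a resolution whose exceptional locus $E=\bigcup E_i$ is a nonempty simple normal crossings divisor. Let $C\subset X$ be a reduced curve whose strict transform $C'$ meets $E$ only at smooth points $p_1,\dots,p_e$ of $E$. Every curve has this form for a suitable $Y$. We allow $C'$ to have arbitrary singularities.

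In coordinates $(u,y)$ at $p_j$ with $E=\{u=0\}$, the curve $C'$ has an equation $f_j\in\cF_{n_j}$. The link of $X$ is a plumbed three-manifold. The link of $C$ consists of the closed braids $\beta_{f_j}$, placed in solid tori around $e$ fibers of the plumbing. By the \emph{marked graph} we mean the weighted dual graph of $E$, with an arrow labelled $n_j$ on the component containing $p_j$.

\begin{thm}\label{mainthm1}
There are rational functions $c_{\lambda_1,\dots,\lambda_e}(t)$, depending only on the marked graph, such that
$$Z_C(t)=\sum_{\lambda_j\vdash n_j}c_{\lambda_1,\dots,\lambda_e}(t)\prod_{j=1}^e\chi^{\lambda_j}(\beta_{f_j}).$$
The same holds for $P_C(t)$, with other coefficients.
\end{thm}

Thus both series are values of link invariants that satisfy the HOMFLY skein relation in each of the solid tori. For example, if $C_m$ has local equation $y^2=u^m$ at $p_1$ and is otherwise fixed, then
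$$Z_{C_{m+2}}=(1-t)Z_{C_{m+1}}+tZ_{C_m}.$$
The curves in the theorem have unbounded embedding dimension and need not be Gorenstein. Their $\delta$-invariants were expressed through the embedded topology in \cite{CLMN}.

The hypothesis on $X$ cannot be weakened.

\begin{thm}\label{mainthm2}
Let $X$ be a normal surface singularity that is not rational. Then there are reduced curves $C_0,C_1\subset X$ with the same embedded resolution graph and $Z_{C_0}\neq Z_{C_1}$.
\end{thm}

\subsection{Type $A$ singularities}

On the surface $xz=w^r$ we can evaluate the stable pairs series. A general automorphism with $w\mapsto w+cz$ moves any given curve so that it has no branch in $\{x=0\}$. The curve then projects birationally onto a plane curve $C^+=\{f(x,w)=0\}$.

\begin{thm}\label{mainthm3}
Let $C\subset\{xz=w^r\}$ be a reduced curve with no branch in $\{x=0\}$, and let $d=\dim\cO_C/\cO_{C^+}$. Then $t^dP_C(t)$ is the value of $\ch\beta_f$ under the specialization of power sums
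$$p_k\mapsto\frac{1}{1-t^k}\quad\text{if }r+1\nmid k,\qquad\qquad p_k\mapsto\frac{-r}{1-t^k}\quad\text{if }r+1\mid k.$$
\end{thm}

Since $P_C(0)=1$, the formula also determines $d$. For three lines on the quadric cone, $\beta_f$ is the full twist and we obtain $P_C=(1-t+t^2-t^3+t^4)/(1-t)^3$.

The closest earlier work is due to Diaconescu, Porta, Sala, and Vosoughinia \cite{DPSV}. They use pagoda flops to relate stable pairs on certain space curves to flag Hilbert schemes of plane curves, and they evaluate the result for a family of torus-invariant complete intersections. Theorem \ref{mainthm3} requires no torus action and no complete intersection hypothesis.

\subsection{Strategy and outline}

Fix all the data in Theorem \ref{mainthm1} except one germ $f\in\cF_n$, and regard $Z_C$ as a function of $f$. We show that, as the fixed data vary, these functions span a space of dimension at most $p(n)$, the number of partitions of $n$. By \eqref{maulik}, planar curves already supply all $p(n)$ characters. So every function in the span is a trace.

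The dimension bound is proven by counting points over finite fields. In Section 2, we replace ideals on $C$ by sheaves on $Y$, which may be arbitrarily thick along $E$. In Section 3, we factor their count over the points of $E$. Factorizations of this kind, indexed by the generic structure along a curve, appear in \cite{Ma} for stable pairs and in \cite{Sc,Me} for nilpotent endomorphisms. Section 4 is the main step: the factor at a point of $C'$ depends linearly on $p(n)$ series attached to $f$. This is analogous to a Shalika germ expansion; compare \cite{KTs}. In Section 5, we prove Theorems \ref{mainthm1} and \ref{mainthm2}. In Section 6, we identify the $p(n)$ series and deduce Theorem \ref{mainthm3}.

\subsection{Further directions}

We do not have a closed formula for the coefficients in Theorem \ref{mainthm1} for a general graph. We also do not prove that they come from a functional on the skein module of the whole three-manifold. A refinement involving link homology would need care, since Su \cite{Su} has disproved the expected one for planar curves.

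\section{Sheaves on the resolution}

In this section, we express both series in terms of sheaves on $Y$. We work over any field $k$, with $X$ the spectrum of a complete local $k$-algebra $R$ with residue field $k$. We assume that $E_i\cong\PP^1_k$, and that the nodes of $E$ and the points $p_j$ are $k$-rational.

\subsection{Stable sheaves}

Put $S_i=\cO_{E_i}(-1)$. We call a coherent sheaf $G$ on $Y$ \emph{stable} if
$$\Hom(S_i,G)=\Hom(G,S_i)=0\quad\text{for all }i.$$
Conditions of this type come from the theory of perverse coherent sheaves \cite{Br,NY}. We prove what we need directly.

\begin{lem}\label{vanishing}
\begin{enumerate}
\item[(i)] A coherent sheaf $G$ is globally generated if and only if $\Hom(G,S_i)=0$ for all $i$. In that case $H^1(G)=0$.
\item[(ii)] If $N\ne0$ is supported on $E$ and $\Hom(S_i,N)=0$ for all $i$, then $H^0(N)=0$ and $H^1(N)\neq0$.
\end{enumerate}
\end{lem}

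\begin{proof}
A globally generated sheaf has no maps to $S_i$, and has no $H^1$ because $H^1(\cO_Y)=0$. Conversely, suppose $\Hom(G,S_i)=0$ for all $i$. Then $H^1(G\otimes\cO_{E_i}(a))=0$ for $a\ge-1$.

Repeating Laufer's computation sequence for the fundamental cycle \cite{La} gives a cofinal sequence of cycles with $D_0=0$, $D_{m+1}=D_m+E_{i_m}$, and $D_m\cdot E_{i_m}\le1$. The first component $E_{i_0}$ can be prescribed. The graded pieces of the filtration $\cO(-D_m)G$ are quotients of sheaves $G\otimes\cO_{E_i}(a)$ with $a\ge-1$. Hence $H^1(G)=0$ by the theorem on formal functions. If $G\neq0$ is supported on $E$, we choose $E_{i_0}$ meeting the support and also get $\chi(G)>0$.

Now let $N$ be the quotient of $G$ by the subsheaf generated by global sections. It is supported on $E$, has no cohomology, and has no maps to any $S_i$. So $N=0$, which proves (i).

In (ii), the sheaf $N$ is pure of dimension one, since every skyscraper $k(p)$ is a quotient of some $S_i$. The duality $\mathcal{E}xt^1(-,\omega_Y)$ fixes each $S_i$. So the dual of $N$ is globally generated, and Serre duality gives the claim.
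\end{proof}

\begin{prop}\label{equivalence}
The functor $H^0$ is an equivalence from stable sheaves to finitely generated $R$-modules with no nonzero submodule of finite length. If $G'$ is globally generated and $G$ is stable, then
$$\Hom(G',G)=\Hom_R(H^0(G'),H^0(G)).$$
\end{prop}

\begin{proof}
The kernel of $\pi^*H^0(G')\to G'$ is supported on $E$, and it has no $H^1$ since the map is surjective on sections. By Lemma \ref{vanishing}(ii), it has no nonzero map to $G$. The last assertion follows by adjunction, and it gives full faithfulness. The same lemma shows that a stable sheaf has no sections supported on $E$.

Let $J$ be a module with no nonzero submodule of finite length. Since $R\pi_*L\pi^*J=J$, there is an exact sequence
$$0\to H^1(L_1\pi^*J)\to J\to H^0(\pi^*J)\to0.$$
The first term has finite length, so it vanishes. Let $N\subset\pi^*J$ be the largest subsheaf that is an iterated extension of quotients of the $S_i$. Then $H^1(N)=0$, and $H^0(N)=0$ because it is a submodule of $J$ of finite length. So $\pi^*J/N$ is stable, with module of sections $J$.
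\end{proof}

\subsection{Pairs}

Duality with respect to $\omega_C$ exchanges ideals of colength $m$ with fractional ideals containing $\omega_C$ with colength $m$. So both series count fractional ideals containing $F/F(-C)$. Here $F=R$ for $P_C$, and $F=\omega_R(C)$ for $Z_C$.

Let $\cL$ and $\cL'$ be the pullbacks of $F$ and $F(-C)$, modulo torsion. They are line bundles (compare \cite{Es}). Indeed, the double dual of $\cL$ is nef, hence globally generated by Lemma \ref{vanishing}, and its sections lie in $F$. The same argument shows that $\cL$ is the largest nef bundle among its twists by exceptional divisors, and likewise for $\cL'$. Write $\cL'=\cL(-C'-D)$ and $\ell_i=\cL\cdot E_i$. It follows that the exceptional cycle $D\geq0$ and the integers $\ell_i$ depend only on the marked graph.

The sheaf $\cL|_{C'+D}$ is globally generated, with module of sections $F/F(-C)$. By Proposition \ref{equivalence}, our fractional ideals correspond to maps from $\cL|_{C'+D}$ to stable sheaves that are isomorphisms away from $E$. We now twist by $\cL^{-1}$.

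A \emph{pair} is a pure one-dimensional sheaf $G$ with a map $\sigma:\cO_{C'+D}\to G$ that is an isomorphism away from $E$. Its \emph{index} is $\chi(\coker\sigma)-\chi(\ker\sigma)$. It defines two vector bundles on each $E_i$:
$$V_i(G)=(G|_{E_i})/\text{torsion},\qquad W_i(G)=\mathcal{H}om(\cO_{E_i},G).$$

\begin{cor}\label{pairs}
The fractional ideals counted by the coefficient of $t^m$ correspond bijectively to isomorphism classes of pairs of index $m$ such that, for each $i$, the line summands of $V_i(G)$ have degree at least $-\ell_i$ and those of $W_i(G)$ have degree at most $-\ell_i-2$. These pairs have no nontrivial automorphisms.
\end{cor}

\section{Product formula}

In this section and the next, $k=\mathbb{F}_q$. We write $\mathsf{Z}(t)$ for either of our two series, with Euler characteristics replaced by numbers of $k$-points. Sums and products of nonnegative terms take values in $[0,\infty]$.

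\subsection{Flags}

A \emph{flagged pair} is a pair together with full flags of subbundles in all $V_i(G)$ and $W_i(G)$. Its numerical invariant $\nu=(m,\mathbf d)$ consists of the index $m$ and the list $\mathbf d$ of degrees of the successive quotients of the flags. Let $\mathsf{M}(\nu)$ be the number of flagged pairs with invariant $\nu$, weighted by $1/|\Aut|$.

A bundle on $\PP^1$ with a flag of degrees $d_1\ge\dots\ge d_r$ is isomorphic to $\bigoplus\cO(d_j)$. The number of such flags on this bundle is positive and depends only on $q$ and the $d_j$. So Corollary \ref{pairs} gives
\begin{equation}\label{flagsum}
\mathsf{Z}(t)=\sum_{m,\mathbf d}a(\mathbf d)\,t^m\,\mathsf{M}(m,\mathbf d),
\end{equation}
where $a(\mathbf d)\ge0$ depends only on $\mathbf d$, $q$, and the $\ell_i$.

\subsection{Generic types}

At the generic point of $E_i$, a flagged pair gives the following \emph{datum} over a discrete valuation ring with maximal ideal $\fp=(u)$: a module $M$ of finite length, an element $\sigma\in M$, and full flags in $M/uM$ and in $M[u]=\ker u$.

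\begin{lem}\label{normalform}
Every datum is isomorphic to one of the form
$$M=\bigoplus_j\fp^{a_j}/\fp^{b_j},\qquad a_j\le0\le b_j,\quad a_j<b_j,\qquad\sigma=(1,\dots,1),$$
in which both flags are coordinate flags. One can choose such representatives of the isomorphism classes independently of the valuation ring, and with the following property. If an endomorphism preserves the flags and kills $\sigma$, then its $j$-th diagonal entry is a non-unit whenever $b_j>0$.
\end{lem}

\begin{proof}
Filter $M/uM$ by the images of $M[u^l]$, and filter $M[u]$ by its intersections with $u^{l-1}M$. Multiplication by $u^{l-1}$ identifies the $l$-th graded pieces. By the Bruhat decomposition, this common piece has a basis adapted to both induced flags. Lift each basis vector to $v\in M/uM$ and to $w\in M[u]$, staying in the corresponding steps of the filtrations and flags. Lift $v$ to $e\in M[u^l]$. Since $u^{l-1}e-w\in u^lM[u^{l+1}]$, we can change $e$ by an element of $uM[u^{l+1}]$ so that $u^{l-1}e=w$. The vectors $e$ decompose $M$ into cyclic summands $M_j$ adapted to both flags. Rescaling them puts $\sigma$ in the stated form.

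By Krull--Schmidt, modules with two flags are therefore classified by the lengths of the $M_j$ and their two orderings. The ring $\fB$ of flag-preserving endomorphisms is the sum of its matrix entries. Each entry is $\Hom(M_j,M_{j'})$ or $\fp\Hom(M_j,M_{j'})$, according to a rule involving only the lengths and orderings. Two generators of a cyclic module over an Artinian ring differ by a unit. So the orbit of $\sigma$ under $\fB^\times$ is determined by $\fB\sigma=\bigoplus\fp^{c_j}M_j$. The exponents $c_j$ do not depend on the valuation ring.

Choose representatives for which $\sigma$ has as few nonzero components as possible. Suppose $g\in\fB$ kills $\sigma$ and $g_{jj}$ is a unit. Then the automorphism $1+g_{jj}^{-1}\sum_{j'\neq j}g_{jj'}$ removes the $j$-th component of $\sigma$ and keeps the others. By minimality this component was already zero, so $b_j=0$.
\end{proof}

We call a summand \emph{free} if $b_j=0$. A choice of representative for each $E_i$, with every $b_{ij}$ at most the multiplicity of $E_i$ in $D$, defines a \emph{model} flagged pair
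$$G^0=\cO_{C'}\oplus\bigoplus_{i,j}\cO_Y(-a_{ij}E_i)/\cO_Y(-b_{ij}E_i),\qquad\sigma=(1,\dots,1).$$
Every flagged pair is generically isomorphic to exactly one model. The list of models and, by Riemann--Roch, their invariants $\nu(G^0)$ depend only on the marked graph.

\subsection{Local factors}

Fix a model and a closed point $p\in E$. Let $U_p$ be the localization of the completed stalk $G^0_p$ at the generic points of its support. Let $\Lambda_p$ be the set of $\widehat{\cO}_{Y,p}$-submodules of $U_p$ that are commensurable with $G^0_p$ and contain $\sigma$. We call these \emph{lattices}. For $G\in\Lambda_p$, let $\nu_p(G)$ record the index of $G$, and the indices of the graded pieces of $V_i(G)$ and $W_i(G)$. All indices are $k$-dimensions relative to the model.

Let $H_p$ be the locally compact group of automorphisms of $U_p$ that preserve $\sigma$ and the flags. It acts on $\Lambda_p$ with compact open stabilizers. We normalize Haar measure so that $K_p=\Stab(G^0_p)$ has volume $1$.

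By Lemma \ref{normalform}, the diagonal entries of an element of $H_p$ are $1$ modulo $\fp$ at the summands that are not free. The element therefore shifts $\nu_p$ by a fixed linear function of the orders at $p$ of its free diagonal entries modulo $\fp$. This function is injective, already on the degree coordinates. Let $H_p^1$ be the subgroup on which these orders vanish. It is an extension of a compact group by a unipotent one, so it has no nontrivial positive characters and is unimodular. Define
\begin{equation}\label{localmass}
\sm_p(\nu)=\sum_{G\in H^1_p\backslash\Lambda_p,\ \nu_p(G)=\nu}\frac1{\vol\Stab(G)}.
\end{equation}

\begin{prop}\label{product}
We have
$$\mathsf M(\nu)=\sum_{G^0}\mathsf{v}(G^0)\sum_{(\nu_p)}\ \prod_{p\in E}\sm_p(\nu_p),$$
where $\mathsf v(G^0)>0$ depends only on $q$, the marked graph, and the chosen representatives. The inner sum is over finitely supported families with $\nu(G^0)+\sum\nu_p=\nu$. These are taken modulo the shifts given by one divisor of degree zero on $E_i$ for each free summand along $E_i$.
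\end{prop}

\begin{proof}
Let $H$ be the automorphism group of the generic data of $G^0$. Flagged pairs with a generic identification with $G^0$ are the elements of the restricted product $\Lambda=\prod'\Lambda_p$. Forgetting the identification means dividing by $H$. Let $H_{\Ad}\subset\prod'H_p$ be the subgroup on which all free diagonal entries have degree zero. It contains $H$ as a discrete subgroup, and it preserves $\nu$.

We compute the covolume $\mathsf v(G^0)$ of $H$. Let $h$ be the number of free summands. Their diagonal entries map $H$ onto a product of $h$ copies of $k(\PP^1)^\times$. The kernel is $1+\mathfrak n$ for a nilpotent ring $\mathfrak n$. Let $\cN$ be the coherent sheaf of elements of $\mathfrak n$ that preserve $G^0$. Filtering by powers of $\mathfrak n$ reduces to additive groups, and shows that $1+\mathfrak n$ has covolume $q^{-\chi(\cN)}$ in its adelic group. Since $\operatorname{Pic}^0(\PP^1)=0$, we get
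$$\mathsf v(G^0)=q^{-\chi(\cN)}(q-1)^{-h}.$$

Let $\mathcal B$ be the sheaf of flag-preserving endomorphisms of the exceptional summand of $G^0$. Evaluation at $\sigma$ and the free diagonal entries give an exact sequence
$$0\to\cN\to\mathcal B\to\mathcal B\sigma\oplus\bigoplus_{\text{free}}\cO_{E_i}\to0 .$$
As in Lemma \ref{normalform}, both $\mathcal B$ and $\mathcal B\sigma$ are sums of sheaves $\cO(-aE_i)/\cO(-bE_i)$, with exponents determined by the representatives. So Riemann--Roch computes $\chi(\cN)$ from the graph.

Since $H_\Ad$ has a discrete subgroup of finite covolume, it is unimodular. The weighted number of $H$-orbits in the $H_\Ad$-orbit of $G\in\Lambda$ is $\mathsf v(G^0)/\vol\Stab(G)$. Finally, the quotient of $H_\Ad$ by $\prod'H^1_p$ is the group of divisors in the statement, and it acts freely on the families $(\nu_p)$. For a fixed family, the sum over orbits of $\prod'H^1_p$ is the product of the sums \eqref{localmass}.
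\end{proof}

\begin{cor}\label{isolate}
The series $\mathsf Z(t)$ depends only on $q$, the marked graph, and the germs $f_1,\dots,f_e$. For $p=p_j$, it has the form
$$\mathsf Z(t)=\sum_{G^0,m,\mathbf d}c(G^0,\mathbf d)\,t^m\,\sm_p(m,\mathbf d),$$
where the $c(G^0,\mathbf d)$ are formal series in $t^{\pm1}$ with coefficients in $[0,\infty]$, independent of $f_j$.
\end{cor}

\begin{proof}
The function $\sm_p$ depends only on the representatives and on the formal germ of $(Y,E,C')$ at $p$. Given two configurations, we can match the closed points of each $E_i$ by a bijection that preserves degrees, nodes, and the points $p_j$. Corresponding formal germs are then isomorphic. Both claims now follow from \eqref{flagsum} and Proposition \ref{product}.
\end{proof}

\section{Local calculation}

In this section, we study how $\sm_p$ depends on the equation $f$ of $C'$ at $p=p_j$. Write $n=n_j$ and
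$$A=k[[u,y]],\qquad K=k((y)),\qquad B=K[[u]],\qquad\cO_f=A/(f).$$
Then $U_p=Q\oplus M$, where $Q=\cO_f[1/u]$ and $M$ is a $B$-module of finite length. We now write the section as $(1,\sigma)$. The objects $M$, $\sigma$, and $H^1_p$ do not depend on $f$.

\subsection{Modules with a vector}

The first part of the next lemma is the classification of enhanced nilpotent orbits \cite{AH,Tr}. The lemma holds for any field $K$.

\begin{lem}\label{enhanced}
Let $N=\End(M)\sigma$ and $N'=M/N$. The Jordan types of $N$ and $N'$ determine $(M,\sigma)$ up to isomorphism, and
$$\dim\End M=\dim\End N+\dim\End N'.$$
Let $\mathfrak a\subset\End M$ be the annihilator of $\sigma$, and let $\xi\in\Ext^1(N',N)$ be the class of $M$. There is an exact sequence
\begin{equation}\label{tangent}
0\to\Hom(N',N)\to\mathfrak a\to\End N\oplus\End N'\to N\oplus\Ext^1(N',N)\to0,
\end{equation}
whose last map is $(g,g')\mapsto(g\sigma,\,g\xi-\xi g')$.
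\end{lem}

\begin{proof}
Write $M$ as a sum of cyclic modules of lengths $\lambda_i$. Since $N$ is stable under all endomorphisms, it is a sum of submodules of these, of lengths $\mu_i$. The projections and inclusions between summands show that $\mu_i$ and $\lambda_i-\mu_i$ are weakly increasing functions of $\lambda_i$. So the two types determine $N\subset M$, and the dimension formula follows from $\dim\End M=\sum_{i,j}\min(\lambda_i,\lambda_j)$. Two generators of the $\End(M)$-module $N$ differ by a unit, so $\sigma$ is determined as well.

For any submodule $N$, the ring $\End(M;N)$ of endomorphisms preserving it fits into an exact sequence
$$0\to\Hom(N',N)\to\End(M;N)\to\End N\oplus\End N'\to\Ext^1(N',N).$$
The outer terms have the same dimension. Hence
\begin{equation}\label{endbound}
\dim\End(M;N)\ge\dim\End N+\dim\End N',
\end{equation}
with equality exactly when the last map is onto. In our case equality holds, and $\End M\to N$ is onto by definition. This gives \eqref{tangent}.
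\end{proof}

\subsection{Reduction modulo $u$}

The filtration $N\subset Q\oplus N\subset Q\oplus M$ cuts a lattice $G$ into three graded pieces
$$G_1\subset N,\qquad G_2\subset Q,\qquad G_3\subset N'.$$
The middle piece is a fractional ideal containing $1$. The lattices $V(G)$ and $W(G)$ are the image of $G$ in $M/uM$ and its intersection with $M[u]$. We have
$$\nu_p(G)=(\dim G_2/\cO_f,\,0)+\nu'(G),$$
where $\nu'(G)$ is determined by $V(G)$, $W(G)$, and the indices of $G_1$ and $G_3$. Let $\sm(f,I,\nu')$ be the sum of $1/\vol\Stab(G)$ over the $H_p^1$-orbits with $G_2=I$ and $\nu'(G)=\nu'$.

\begin{prop}\label{depthzero}
For fixed $\nu'$, the number $\sm(f,I,\nu')$ depends on $(f,I)$ only through the isomorphism class of the $k[[y]]$-module $I/uI$ together with the image of $1$.
\end{prop}

\begin{proof}
We write $\sm(f,I,\nu')$ as an expectation over random presentation matrices, and then perturb the matrices.

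\emph{Step 1: enlarging the group.}
Fix Haar measures on the spaces in \eqref{tangent}, compatible with exactness. The group $\Gamma=\Aut(M,\sigma)$ is open in $1+\mathfrak a$, and it acts on $\Lambda_p$ without changing $G_2$. Give it the right Haar measure that agrees with the additive measure near $1$. Let $\Delta(g)$ be the modulus of conjugation by $g$ on $\mathfrak a$, and let $\Gamma_G$ be the stabilizer of $G$.

The double coset $H_p^1g\Gamma_G$ has measure $\Delta(g)\vol(\Gamma_G)/\vol\Stab(gG)$ in $H^1_p\backslash\Gamma$. So the orbit $\Gamma G$ contributes $\rho_0(G)/\vol(\Gamma_G)$ to $\sm(f,I,\nu')$, where
$$\rho_0(G)=\int_{H^1_p\backslash\Gamma}\mathbf 1[\nu'(gG)=\nu']\,\Delta(g)^{-1}dg .$$
This integral depends only on $V(G)$, $W(G)$, and the indices of $G_1$ and $G_3$.

\emph{Step 2: random extensions.}
Fix $G_1$ and $G_3$. These modules and $I$ have projective dimension at most one over $A$. Let $\Omega$ be the compact space of triples $(\phi,\sigma',\eta)$, chosen successively as follows.
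\begin{enumerate}
\item[(a)] $\phi\in\Ext^1_A(I,G_1)=\Hom_A(I,N/G_1)$. This group has order $q^{n\dim N}$, and $\phi$ defines an extension $G_{12}\subset Q\oplus N$.
\item[(b)] $\sigma'\in N$ satisfies $(1,\sigma')\in G_{12}$. Such elements form a coset of $G_1$.
\item[(c)] $\eta\in\Ext^1_A(G_3,G_{12})$. This group contains $\Ext^1_A(G_3,G_1)$, with quotient $\Ext^1_A(G_3,I)$ of order $q^{n\dim N'}$.
\end{enumerate}
Making each choice uniformly defines a probability measure on $\Omega$. Localization gives a local homeomorphism $\Omega\to N\oplus\Ext^1(N',N)$. The pullback of Haar measure is our probability measure multiplied by
$$\vol(\Omega)=q^{n\dim M}\vol(G_1)\vol\Ext^1_A(G_3,G_1).$$
Here the volume of a finitely generated $k[[y]]$-module includes the order of its torsion as a factor.

The compact group $\Pi=\Aut G_1\times\Aut G_3$ acts on $\Omega$. Call a point \emph{admissible} if the generic extension and vector that it defines are isomorphic to $(N\subset M,\sigma)$. The admissible $\Pi$-orbits correspond bijectively to the $\Gamma$-orbits of lattices with middle piece $I$ and outer pieces isomorphic to $G_1$ and $G_3$.

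Let $G$ be such a lattice, and form $\Omega$ using its own outer pieces. It defines a point of $\Omega$ lying over $(\sigma,\xi)$. The derivative of the orbit map at this point is the last map in \eqref{tangent}, which is onto. The stabilizer is $\Gamma_G/(1+\Hom(G_3,G_1))$. So the orbit is open and has probability $\kappa(G_1,G_3)/\vol(\Gamma_G)$, where
$$\kappa(G_1,G_3)=\vol(\Pi)\vol\Hom(G_3,G_1)/\vol(\Omega).$$
Put $\rho(G)=\rho_0(G)/\kappa(G_1,G_3)$. This is the contribution of an orbit divided by its probability, so it is a function on the admissible part of $\Omega$. Extending it by zero, we obtain
\begin{equation}\label{expectation}
\sm(f,I,\nu')=\sum_{[G_1],[G_3]}\mathbb E[\rho],
\end{equation}
where the sum is over isomorphism classes.

The formula for $\rho(G)$ involves only $V(G)$, $W(G)$, $G_1$, and $G_3$. It is unchanged if we move $G_1$ and $G_3$ by elements of $1+u\End N$ and $1+u\End N'$, since these act unipotently and preserve all the volumes.

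\emph{Step 3: perturbation.}
Write $G_i=\coker\Phi_i$ for $i=1,3$, with $\Phi_i$ a square matrix over $A$. In a $k[[u]]$-basis of $I$, let $\gamma$ be the matrix of $y$ and let $v$ be the vector of $1$. The random extension of Step 2 is the cokernel of $\Phi$, with section $\varsigma$, where
$$\Phi=\begin{pmatrix}\Phi_1&*&*\\0&y-\gamma&*\\0&0&\Phi_3\end{pmatrix},\qquad\varsigma=\begin{pmatrix}*\\v\\0\end{pmatrix}.$$
The starred entries are independent and Haar-distributed in $A$.

Suppose $(\tilde f,\tilde I)$ has the same reduction as $(f,I)$. We can choose bases with $\tilde\gamma\equiv\gamma$ and $\tilde v\equiv v$ modulo $u$. Define $\tilde\Phi$ and $\tilde\varsigma$ using the same starred entries. By \eqref{expectation} and symmetry, it suffices to show that if $(\Phi,\varsigma)$ is admissible, then so is $(\tilde\Phi,\tilde\varsigma)$, with the same value of $\rho$. Identify the cokernel of $\Phi$ over $B$ with $M$, matching the submodule $N$ and the vector $\sigma$.

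Let $\mathcal D$ be the module of block upper triangular matrices over $B$ whose first and last diagonal blocks vanish. Let $\mathcal E$ be the module of pairs $(a,b)$ of block upper triangular matrices with $a_{ii}\Phi_i=\Phi_ib_{ii}$ for $i=1,3$. We claim that
$$\mathcal E\to\mathcal D,\qquad(a,b)\mapsto a\Phi-\Phi b,$$
is onto. The block $y-\gamma$ is invertible over $B$. After triangular row and column operations, we may therefore assume that the middle block row and column of $\Phi$ are those of the identity matrix. The middle row and column of an element of $\mathcal D$ are then obtained from $a_{12}$, $a_{22}$, and $b_{23}$. Modulo the contributions of $a_{13}$ and $b_{13}$, the corner block is an element of $\Ext^1(N',N)$. Every such element is obtained from the diagonal blocks, by \eqref{tangent}. This proves the claim.

By Nakayama's lemma, the map $(a,b)\mapsto a\Phi-\tilde\Phi b$ is also onto. Since $\tilde\Phi-\Phi\in u\mathcal D$, we find $(a,b)\in\mathcal E$ with $\tilde\Phi-\Phi=u(a\Phi-\tilde\Phi b)$, that is,
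$$(1+ua)\Phi=\tilde\Phi(1+ub).$$
This identifies the cokernel of $\tilde\Phi$ over $B$ with $M$, preserving $N$. The vector $\tilde\varsigma$ becomes an element of $\sigma+uN=(1+u\End M)\sigma$. After composing with an element of $1+u\End M$, it becomes $\sigma$. So $(\tilde\Phi,\tilde\varsigma)$ is admissible.

The lattices $V$ and $W$ are computed from the cokernel and kernel of the presentation matrix modulo $u$. The two matrices agree modulo $u$, and all our changes act as the identity on this cokernel and kernel. So $V$ and $W$ are the same for the two extensions. The outer pieces have moved by elements of $1+u\End N$ and $1+u\End N'$. Hence $\rho$ is the same.
\end{proof}

\subsection{Dimension bound}

For $\lambda\vdash n$, define
\begin{equation}\label{psi}
\Psi_\lambda(f)=\sum_{I\supset\cO_f,\ I/uI\text{ of type }\lambda}t^{\dim I/\cO_f},
\end{equation}
where the type is the Jordan type of $y$.

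\begin{prop}\label{bound}
As a function of $f$, the series $\mathsf Z(t)$ is an $\mathbb R((t))$-linear combination of the $p(n)$ functions $\Psi_\lambda$.
\end{prop}

\begin{proof}
Consider functions $\theta$ on the finite set of isomorphism classes of pairs $(T,v)$, where $T$ is a $k[[y]]$-module of length $n$ and $v\in T$. Put
$$\Psi_\theta(f)=\sum_{I\supset\cO_f}\theta(I/uI,1)\,t^{\dim I/\cO_f}.$$
By Corollary \ref{isolate} and Proposition \ref{depthzero}, $\mathsf Z(t)$ is a combination of the $\Psi_\theta$ with $\theta$ the indicator function of a class. The coefficients are independent of $f$, and all terms are nonnegative. Since $\mathsf Z(t)$ is a power series with finite coefficients, the coefficient of each nonzero $\Psi_\theta$ lies in $\mathbb R((t))$. It remains to express $\Psi_\theta$ through the $\Psi_\lambda$.

By Lemma \ref{enhanced}, the classes $(T,v)$ are labelled by the types $(\mu,\mu')$ of $\End(T)v$ and its quotient. For each label, let $\theta_{\mu,\mu'}(T,v)$ be the number of submodules $T'\ni v$ of type $\mu$ with $T/T'$ of type $\mu'$. It is nonzero on the class $(\mu,\mu')$. Suppose it is nonzero on $(T,v)$. By \eqref{endbound}, $\dim\End T$ is at least its value on the class $(\mu,\mu')$. If equality holds, then $T'$ is stable under $\End T$ and so contains $\End(T)v$. In that case either $\dim\End(T)v<|\mu|$, or $(T,v)$ is the class $(\mu,\mu')$. By triangularity, the $\theta_{\mu,\mu'}$ form a basis of functions. (Compare the mirabolic Hall bimodule of \cite{FGT}.)

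The series for $\theta_{\mu,\mu'}$ counts chains $uI\subset J\subset I$ with $1\in J$. If we choose $J$ first, then $I$ is determined by the submodule $uI/uJ\subset J/uJ$, which has type $\mu'$ and quotient of type $\mu$. Therefore
$$\Psi_{\theta_{\mu,\mu'}}=t^{|\mu'|}\sum_\lambda g^\lambda_{\mu\mu'}(q)\,\Psi_\lambda,$$
where $g^\lambda_{\mu\mu'}$ is the Hall polynomial.
\end{proof}

\section{Proof of main theorems}

In this section, we prove Theorems \ref{mainthm1} and \ref{mainthm2}. We return to complex germs, and we interpret \eqref{psi} using Euler characteristics.

To pass from finite fields to $\CC$, we use a theorem of Katz \cite{Ka}. Consider an integer combination of varieties defined over a finitely generated subring of $\CC$. If its point count vanishes for every map from this ring to a finite field, then its Hodge--Deligne polynomial, and hence its Euler characteristic, vanishes. Any finite collection of our surfaces, resolutions, coordinates, and curves can be spread out over such a ring, so that all fibers satisfy the hypotheses of Section 2.

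\subsection{Preliminaries}

We write $g[\varphi(t)\bx]$ for the substitution $p_k\mapsto\varphi(t^k)p_k$. We need the following facts about Hecke characters \cite{Jo,Ra}.

The irreducible representations are defined over $\ZZ[t^{\pm1}]$. The map $\ch$ sends juxtaposition of braids to multiplication, and at $t=1$ it gives the power sum of the cycle type. For a partition $\rho$, let $\alpha_\rho$ be the juxtaposition of the braids $T_1\cdots T_{\rho_j-1}$. Then
\begin{equation}\label{ram}
\ch\alpha_\rho=(1-t)^{-\ell(\rho)}\,h_\rho[(1-t)\bx].
\end{equation}
These form a basis of symmetric functions, and every $\ch\beta$ is a $\ZZ[t^{\pm1}]$-linear combination of them.

Composition with the full twist acts by an operator $\tau$ that multiplies each $s_\lambda$ by a power of $t$. The colored Hopf link formula of Morton and Lukac \cite{ML} gives, for $\lambda\vdash n$ and $g\in\Sym_m$,
\begin{equation}\label{hopf}
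\langle\tau(s_\lambda g)\rangle=t^{nm}\,\langle\tau s_\lambda\rangle\cdot(\tau g)(t^{-\lambda_1},t^{1-\lambda_2},t^{2-\lambda_3},\dots).
\end{equation}
The germs
\begin{equation}\label{basisgerms}
\prod_j\left((y-ju)^{\rho_j}-u^{\rho_j+1}\right),\qquad\rho\vdash n,
\end{equation}
have characters $\tau\ch\alpha_\rho$. These form a basis of $\Sym_n$, with the same $\ZZ[t^{\pm1}]$-span as the $\ch\alpha_\rho$.

We also need a form of the stabilization argument of \cite{BRV}.

\begin{lem}\label{rational}
Let $C$ have $b$ branches, and let $c$ be the colength of its conductor in the normalization $\tilde\cO$. Then $(1-t)^bZ_C$ is a polynomial of degree at most $c$. The series $(1-t)^bP_C$ is a polynomial, and so is $(1-t)^b\Psi_\lambda(f)$ if $C=\{f=0\}$.
\end{lem}

\begin{proof}
Let $\varpi_j$ be uniformizers of the branches, and let $c_j$ be the exponents of the conductor. Every fractional ideal is uniquely $\varpi^{a}J$ with $a\in\ZZ^b$ and $J\tilde\cO=\tilde\cO$. Such a $J$ contains the conductor and a unit, so its colength in $\tilde\cO$ is at most $\delta=\dim\tilde\cO/\cO_C$.

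The condition $\varpi^aJ\subset\cO_C$ forces $a\ge0$, and it depends on $a$ only through the numbers $\min(a_j,c_j)$. The colength of this ideal is $|a|+\dim\tilde\cO/J-\delta\le|a|$. So $Z_C$ is a sum, over $0\le a_j\le c_j$, of Laurent polynomials of degree at most $|a|$ divided by $(1-t)^{\#\{j:a_j=c_j\}}$. This proves the first claim. The others follow in the same way from the condition $\varpi^{-a}\in J$, since the Jordan type depends only on $J$.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm1}}

Fix $n$. Choose $X$, $Y$, the points $p_j$ with their coordinates, and all local equations except one, which ranges over $\cF_n$. Then $Z_C$ and $P_C$ become functions $\cF_n\to\QQ(t)$. Let $\mathcal S$ be the $\QQ(t)$-span of these functions, for all choices, together with the functions $\Psi_\lambda$.

Take $p(n)+1$ of the spanning functions and evaluate them at $p(n)+1$ germs. By Proposition \ref{bound}, the corresponding determinant of point-counting series vanishes for every specialization to a finite field. By Katz's theorem, applied to each coefficient, the determinant of Euler characteristic series vanishes too. Hence
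$$\dim\mathcal S\le p(n).$$

Now take $X=\CC^2$, and let $Y$ be its blowup, with chart $(u,y)\mapsto(u,uy)$. Place $f$ at $(0,0)$ and the smooth germ $u=(y-j)^{\rho_j}$ at $(0,j)$, where $\rho$ is any partition. The braid of the resulting plane curve is the juxtaposition of $\beta_f$ and $\alpha_\rho$, followed by a full twist. By \eqref{maulik} and \eqref{ram}, the space $\mathcal S$ contains
$$f\mapsto\langle\tau(g\cdot\ch\beta_f)\rangle$$
for every symmetric function $g$.

The evaluations in \eqref{hopf}, for distinct $\lambda$, are distinct ring homomorphisms. They are therefore linearly independent. Since $\tau$ is invertible and $\langle\tau s_\lambda\rangle\ne0$, it follows that $\mathcal S$ contains each function $f\mapsto\chi^\lambda(\beta_f)$. These $p(n)$ functions are independent, by \eqref{basisgerms}. So they form a basis of $\mathcal S$.

Thus $Z_C$ and $P_C$ are linear in each $\ch\beta_{f_j}$ separately. This gives the expansion in the theorem. Its coefficients are determined by the values on tuples of the germs \eqref{basisgerms}. By Corollary \ref{isolate} and Katz's theorem, these values depend only on the marked graph. \qed

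\subsection{Proof of Theorem \ref{mainthm2}}

Recall that $c\le2\delta$, with equality exactly for Gorenstein curves. In the Gorenstein case, $(1-t)^bZ_C$ is a palindromic polynomial of degree exactly $2\delta$. This follows from \cite[Appendix B]{PT}, applied to a rational curve whose only singularity is $C$. By Lemma \ref{rational}, it suffices to find a Gorenstein curve $C_0$ and a non-Gorenstein curve $C_1$, with the same graph, such that $\delta(C_1)\le\delta(C_0)$.

Take a resolution $Y$ with simple normal crossings. Choose an exceptional cycle $D>0$ such that $\cO(-D)$ and $\omega_Y^{-1}(-D)$ are globally generated and have no $H^1$. Let $B_1$ and $B_2$ be general divisors of these two bundles. Their union consists of disjoint smooth discs transverse to $E$. The image of $B_1$ in $X$ is the divisor of a function $g$ in the maximal ideal. Let $C_0$ be the image of $B_1+B_2$. Then $\omega_X(C_0)$ is free, so $\omega_{C_0}=\omega_X(C_0)/\omega_X$ is cyclic and $C_0$ is Gorenstein.

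The connecting map $H^0(\cO_{B_2}(B_2))\to H^1(\cO_Y)$ is onto, and its target is nonzero because $X$ is not rational. So we can move one disc $\{h=0\}$ of $B_2$ in a family $\{h+\epsilon h'=0\}$ whose class in $\operatorname{Pic}(Y)$ has nonzero derivative. Let $C_\epsilon\subset X$ be the resulting curves. They have the same graph for small $\epsilon$.

Over a small Stein representative of $X$, we have $\operatorname{Pic}^0(Y)=H^1(\cO_Y)/H^1(Y,\ZZ)$. So $\cO(C'_\epsilon-C'_0)$ is nontrivial for all but countably many small $\epsilon$. It has degree zero on each $E_i$, so by negative definiteness it is not the bundle of an exceptional divisor. Hence $\omega_X(C_\epsilon)$ is not cyclic. Since $\omega_X\subset g\,\omega_X(C_\epsilon)$, the quotient $\omega_{C_\epsilon}$ is not cyclic either. Finally, $\delta(C_\epsilon)\le\delta(C_0)$, by upper semicontinuity of $\delta$ in a family of parametrizations. We take $C_1$ to be such a curve $C_\epsilon$. \qed

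\section{Type $A$ calculation}

In this section, we compute the series $\Psi_\lambda$ and prove Theorem \ref{mainthm3}.

\subsection{Jordan types}

Put $\Psi(f)=\sum_\lambda\Psi_\lambda(f)\,h_\lambda$. By torus localization, the coefficient of $x_1^{a_1}x_2^{a_2}\cdots$ in $h_\lambda$ is the Euler characteristic of the variety of flags of submodules, with quotients of lengths $a_i$, in a module of type $\lambda$. So $\Psi(f)$ is the generating series of fractional ideals $I\supset\cO_f$ with a $y$-stable flag in $I/uI$. Such parabolic series are studied in \cite{KT}.

\begin{prop}\label{parabolic}
We have $\Psi(f)=(\ch\beta_f)[\bx/(1-t)]$.
\end{prop}

\begin{proof}
The functions $\Psi_\lambda$ belong to the space $\mathcal S$ of the previous section. So there is a linear operator $\Theta(t)$ on $\Sym_n$ with
$$\Psi(f)[(1-t)\bx]=\Theta(t)\ch\beta_f .$$
We must show that it is the identity.

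We first show that $\Theta$ does not depend on $t$. Let $\ell>n$ be prime. The germ $f_\ell(a,y)=f(a^\ell,y)$ has braid $\beta_f^\ell$, and $\ZZ/\ell$ acts on it by scaling $a$. Its invariant fractional ideals containing $1$ are the modules
$$\tilde I=\bigoplus_{j=0}^{\ell-1}a^{-j}I_j,\qquad I_0\supset I_1\supset\dots\supset I_\ell=uI_0,\quad1\in I_0,$$
where the $I_j$ are fractional ideals for $f$. We have $\tilde I/a\tilde I=\bigoplus I_j/I_{j+1}$ and
$$\dim\tilde I/\cO_{f_\ell}=\ell\dim I_0/\cO_f+\sum_jj\dim I_j/I_{j+1}.$$
An invariant flag in $\tilde I/a\tilde I$ is a choice of flag in each summand. The Euler characteristic of a variety is congruent modulo $\ell$ to that of its fixed locus. Displaying the variable $t$, we obtain
$$\Psi(f_\ell;t)\equiv\Psi(f;t^\ell)\left[(1+t+\dots+t^{\ell-1})\bx\right]\pmod\ell .$$

For a matrix over $\ZZ[t^{\pm1}]$, the trace of the $\ell$-th power is congruent to the $\ell$-th power of the trace. So $(\ch\beta_f^\ell)(t)\equiv(\ch\beta_f)(t^\ell)$. Letting $f$ range over the germs \eqref{basisgerms}, we get $\Theta(t)\equiv\Theta(t^\ell)$ modulo all large primes $\ell$. A rational function invariant under $t\mapsto t^\ell$ is constant, by degree. Hence $\Theta$ is constant, and we write $\Theta p_\rho=\sum\theta_{\lambda\rho}p_\lambda$ with $\theta_{\lambda\rho}\in\QQ$.

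Next we show that $\Theta$ is triangular. Take $f=\prod_j(y^{\rho_j}-ju)$. Suppose $I/uI$ has type $\lambda$, and let $\gamma$ be the matrix of $y$ on $I$. The coefficient of $u^i$ in $f=\det(y-\gamma)$ is a combination of minors of $y-\gamma(0)$ of size at least $n-i$. So it is divisible by $y^{\lambda_{i+1}+\lambda_{i+2}+\cdots}$. For $i\le\ell(\rho)$, its order in $y$ is exactly $\rho_{i+1}+\rho_{i+2}+\cdots$. Therefore $\lambda\ge\rho$ in the dominance order. By \eqref{ram}, $\Theta\ch\beta_f$ is a combination of the $\ch\alpha_\lambda$ with $\lambda\ge\rho$. At $t=1$, the basis $\ch\alpha_\lambda$ specializes to the basis $p_\lambda$, and $\ch\beta_f$ specializes to $p_\rho$. So $\theta_{\lambda\rho}=0$ unless $\lambda\geq\rho$.

Now we show that $\Theta$ is diagonal. By \eqref{ram}, $p_\rho[(1-t)\bx]$ is a $\QQ[t^{\pm1}]$-linear combination of the characters of the germs \eqref{basisgerms}. The same combination of their series $\Psi$ equals
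$$\sum_\lambda\theta_{\lambda\rho}\,\frac{\prod_j(1-t^{\rho_j})}{\prod_j(1-t^{\lambda_j})}\,p_\lambda .$$
By Lemma \ref{rational}, it has no pole at a root of unity other than $1$. If $\lambda>\rho$ and $j$ is the first index where they differ, then $\lambda_j>\rho_j\geq1$. The displayed fraction then has a pole at the primitive $\lambda_j$-th roots of unity. So $\theta_{\lambda\rho}=0$.

Finally, setting every $h_m$ equal to $1$ sends $\Psi(f)$ to $P_C$ for $C=\{f=0\}$. By \eqref{maulik}, this gives $\langle\Theta g\rangle=\langle g\rangle$ for all $g$. Taking $g=p_\rho$ yields $\theta_{\rho\rho}=1$.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm3}}

We have $\cO_C=\cO_{C^+}[w^r/x]$. So a fractional ideal $I$ of $C^+$ is an $\cO_C$-module exactly when $w^r$ acts as zero on $I/xI$. In that case, it contains $\cO_C$ exactly when it contains $1$. Therefore
$$t^dP_C(t)=\sum_{\lambda_1\le r}\Psi_\lambda(f).$$
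This is the image of $\Psi(f)$ under the ring homomorphism determined by
$$\sum_{m\ge0}h_m\zeta^m\mapsto1+\zeta+\dots+\zeta^r=\frac{1-\zeta^{r+1}}{1-\zeta}.$$
Taking logarithms, we see that it sends $p_k$ to $-r$ if $r+1$ divides $k$, and to $1$ otherwise. The theorem now follows from Proposition \ref{parabolic}. \qed

\end{document}
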